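\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\def\R{{\mathbb{R}}}
\def\N{{\mathbb{N}}}
\def\Z{{\mathbb{Z}}}
\def\cL{{\mathcal{L}}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Hydrodynamic limit for the multicolour box-ball system]{Generalized hydrodynamic limit for the\\ multicolour box-ball system on the whole line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Euler-scale hydrodynamic limit for the box-ball system on $\Z$, with any number of colours and any carrier capacity. Soliton sizes may be unbounded, and the initial densities need be neither small nor continuous. The only restriction concerns what can arrive from $-\infty$, and it is void for one-sided configurations. The limit is the unique weak solution of the equations of generalized hydrodynamics. This extends a theorem of Croydon and Sasada, who treated one colour on a half-line, with bounded soliton sizes and under a density condition. As an application, we justify the description of the domain wall problem proposed by Kuniba, Misguich and Pasquier. The proof combines a Greene-type formula for the conserved energies with a maximum principle in the variables that label the solitons.
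\end{abstract}

\maketitle

\section{Introduction}

The box-ball system (BBS) of Takahashi and Satsuma \cite{TS} is a cellular automaton whose configurations split into conserved solitons. Building on the slot decomposition of Ferrari, Nguyen, Rolla and Wang \cite{FNRW}, Croydon and Sasada \cite{CS} showed that, under Euler scaling, the soliton densities obey the equations of generalized hydrodynamics (GHD). Their theorem is for configurations on a half-line, with finitely many soliton sizes, and with a smooth initial profile that satisfies a density condition. Unbounded sizes and two-sided configurations are left open in \cite[Remark 1.2]{CS}. In this article we remove these four restrictions. We do so for every carrier capacity, and for the multicolour BBS, whose solitons have internal degrees of freedom that are exchanged in collisions.

We first describe the model. Fix a number of colours $n\in\N=\{1,2,\dots\}$ and a capacity $\ell\in\N\cup\{\infty\}$. A configuration is an element of $\{0,1,\dots,n\}^\Z$, the letter $0$ being an empty box and the other letters balls. A \emph{carrier} $W$ is a multiset of $\ell$ letters, of which a finite number $|W|$ are balls; it is \emph{empty} if $|W|=0$. On meeting a letter $c$, the carrier puts down its largest letter that is strictly smaller than $c$ or, if it has no such letter, its largest letter. It then picks up $c$ (see \cite{FOY}). A \emph{trajectory} is a family $(\eta_t(x),W(x,t))_{x\in\Z,t\in\Z_+}$ for which this rule gives
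\[
\big(W(x-1,t),\eta_t(x)\big)\longmapsto\big(\eta_{t+1}(x),W(x,t)\big)
\]
for all $x$ and $t$. If $\ell<\infty$, then by compactness every $\eta_0$ is the start of a trajectory, though perhaps of more than one. The system in \cite{CS} has $n=1$ and $\ell=\infty$.

Next we say how solitons are counted. An \emph{ascent} of a finite sequence $\pi$ is a pair of consecutive terms of which the second is strictly larger, and $\mathrm{asc}(\pi)$ is the number of ascents. For a finite word $w$ of length $|w|$ and $a,k\in\Z_+$, set
\begin{equation}\label{Edef}
E^a_k(w):=|w|-\max\sum_{i=1}^a\big(|\pi_i|-k\,\mathrm{asc}(\pi_i)\big),
\end{equation}
where the maximum is over disjoint, possibly empty, subsequences $\pi_1,\dots,\pi_a$ of $w$. For $(a,k)\in\mathcal I:=\{1,\dots,n\}\times\N$, the \emph{number of solitons of type $(a,k)$} in $w$ is
\[
m^a_k(w):=2E^a_k(w)-E^a_{k-1}(w)-E^a_{k+1}(w).
\]
We will see in Proposition \ref{greene} and Remark \ref{tsrem} that, up to boundary errors that do not grow with $|w|$, these are the usual conserved quantities. Type $(1,k)$ refers to solitons of size $k$, and the types with $a\geq2$ describe the colours. We write $\eta(x,y]$ for the word that $\eta$ displays on the sites in $(x,y]$.

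By an \emph{array} we mean an element of $\R^{\mathcal I}$; inequalities between arrays and products of arrays are understood entrywise. Let $C_{ab}:=2\delta_{ab}-\mathbf 1_{\{|a-b|=1\}}$. For a summable array $\rho$, put
\[
(\kappa\rho)^a_k:=\sum_{(b,i)\in\mathcal I}C_{ab}(k\wedge i)\rho^b_i,\qquad \sigma^a_k=\sigma^a_k(\rho):=\delta_{a1}-(\kappa\rho)^a_k .
\]
We call $\rho$ \emph{admissible} if $\rho\geq0$ and $\sigma(\rho)\geq0$. As $C^{-1}$ has positive entries and $(C^{-1})_{a1}\le 1$, this implies $\sum_kk\rho^a_k\leq1$. A \emph{profile} is a measurable function $\rho^0$ on $\R$ whose values are admissible arrays. The bare speeds are $v^a_k:=\delta_{a1}(k\wedge\ell)$, and GHD predicts that
\begin{equation}\label{ghd}
\partial_t\rho+\partial_u(v^{\mathrm{eff}}\rho)=0,\qquad \sigma v^{\mathrm{eff}}=v-\kappa(\rho v^{\mathrm{eff}}).
\end{equation}
For $n=1$ and $\ell=\infty$, these are the equations of \cite{CS}. Since $\rho^a_k$ and $\sigma^a_k$ can vanish together, we work with currents in place of speeds. Section \ref{speedsec} shows that the two formulations agree when $\rho+\sigma>0$.

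\begin{df}\label{weakdef}
A \emph{weak solution} of \eqref{ghd} with initial profile $\rho^0$ is a pair $(\rho,J)$ of measurable array-valued functions on $\R\times\R_+$ with the following properties.\\
(i) $\rho,J\geq0$, and $\sum_{(a,k)}(\rho^a_k+J^a_k)$ is locally bounded.\\
(ii) $\sigma:=\sigma(\rho)$ and $\tilde J:=v-\kappa J$ are non-negative, and $\sigma J=\rho\tilde J$, almost everywhere.\\
(iii) $\iint(\rho\,\partial_tF+J\,\partial_uF)\,du\,dt+\int\rho^0F(\cdot,0)\,du=0$ for all $F\in C_c^\infty(\R\times[0,\infty))$.\\
We always take the version of $\rho$ that is weakly continuous in $t$.
\end{df}

On the whole line one has to exclude solitons that arrive from $-\infty$ in finite time. At the macroscopic level, the relevant condition is that
\begin{equation}\label{nd}
\int_{-\infty}^0\big(\rho^0+\sigma(\rho^0)\big)^1_k\,du=\infty\qquad
\begin{cases}\text{for }k=\ell,&\text{if }\ell<\infty,\\ \text{for all }k\in\N,&\text{if }\ell=\infty.\end{cases}
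\end{equation}
When $\ell<\infty$ we need nothing else. When $\ell=\infty$ the bare speeds are unbounded, and we also use some microscopic information. Following \cite{CKST}, associate with a configuration $\eta$ the path $S$ for which $S(0)=0$ and $S(x)-S(x-1)=1-2\cdot\mathbf 1_{\{\eta(x)\neq0\}}$, and let
\[
D(x):=\sup_{y\leq x}S(y)-S(x).
\]
A trajectory is \emph{standard} if $|W(x,t)|\leq D_t(x)$ for all $x$ and $t$, where $D_t$ is the function $D$ of $\eta_t$. We consider random trajectories with laws $\mathbf P_N$, $N\in\N$, that satisfy one of two conditions.
\begin{itemize}
\item[(A)] $\ell<\infty$, and the initial profile satisfies \eqref{nd}.
\item[(B)] The trajectory is standard, and there are $p>2$ and $\delta\in(0,1)$ for which $\eta_0$ has the following properties. Firstly, $\sup_N\sup_{y\leq0}\mathbf E_N[D(y)^p]<\infty$. Secondly, $Y:=\sup\{|y|:y\leq0,\ S(y)\geq-\delta|y|\}$ is almost surely finite, and $Y/N$ is tight.
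\end{itemize}
Under the assumptions on $\eta_0$ in (B) there is exactly one standard trajectory (Lemma \ref{standard}); for $n=1$ and $\ell=\infty$ it is the dynamics of \cite{CKST}. Condition (B) says nothing about the positive half-line. In particular, it holds for the usual dynamics started from any configuration with no balls on $x\leq0$.

\begin{thm}\label{main}
Fix $n\in\N$, $\ell\in\N\cup\{\infty\}$ and a profile $\rho^0$. Assume \textup{(A)} or \textup{(B)}, and suppose that, for all $(a,k)\in\mathcal I$ and $u_1<u_2$,
\begin{equation}\label{init}
\frac1N\,m^a_k\big(\eta_0(Nu_1,Nu_2]\big)\longrightarrow\int_{u_1}^{u_2}(\rho^0)^a_k(u)\,du
\end{equation}
in $\mathbf P_N$-probability. Then \eqref{ghd} has a unique weak solution $(\rho,J)$ with initial profile $\rho^0$, and, for all $t\geq0$, $(a,k)\in\mathcal I$ and $u_1<u_2$,
\[
\frac1N\,m^a_k\big(\eta_{\lfloor Nt\rfloor}(Nu_1,Nu_2]\big)\longrightarrow\int_{u_1}^{u_2}\rho^a_k(u,t)\,du
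\]
in $\mathbf P_N$-probability.
\end{thm}

\begin{rem}
(a) Admissibility is no restriction, since by Lemma \ref{basic} any limit in \eqref{init} is admissible almost everywhere. Conversely, every profile occurs as such a limit (Lemma \ref{realise}). Under (A), the density of balls may exceed $1/2$ anywhere.\\
(b) The setting of \cite{CS} falls under (B). The solitons counted there agree with ours by Remark \ref{tsrem}, and the classical solution found there is our weak solution by Remark \ref{classical}.\\
(c) Condition \eqref{nd} cannot be dropped from (A). Let $n=1$ and $\ell=2$, and put balls on the negative odd sites, so that $\rho^1_2=\sigma^1_2=0$ for $u<0$. Each pass interchanges $0$ and $1$ on $x\leq0$, whether the load of the carrier alternates between $0$ and $1$ or between $1$ and $2$. If the first option is always taken, then the positive half-line fills with solitons of size $1$. If the second is taken at odd times, then it fills with solitons of size $2$.\\
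(d) We do not claim that (B) is optimal.
\end{rem}

We deduce Theorem \ref{main} from two other results. The first identifies the limit of the integrated densities by a system of equations that can be solved separately at each space-time point. Set
\[
\psi^0(u):=\int_0^u\rho^0,\qquad\phi^0(u):=\int_0^u\sigma(\rho^0),
\]
and let $\Gamma^a_k\subseteq\R^2$ be the closure of the curve $\{((\phi^0)^a_k(u),(\psi^0)^a_k(u)):u\in\R\}$. Given $(u,t)$, we seek a summable array $\psi$ such that
\begin{equation}\label{flow}
\big(\delta_{a1}u-v^a_kt-(\kappa\psi)^a_k,\ \psi^a_k\big)\in\Gamma^a_k\qquad\text{for all }(a,k)\in\mathcal I.
\end{equation}
In the setting of \cite{CS}, $\Gamma^1_k$ is the graph of the integrated density as a function of effective distance, and \eqref{flow} restates the flow $\Upsilon^{-1}\circ\theta_t\circ\Upsilon$ of that paper. Here $\Gamma^a_k$ may have vertical segments.

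\begin{thm}\label{integrated}
Under the assumptions of Theorem \ref{main}, \eqref{flow} has a unique summable solution $\psi(u,t)$ for each $(u,t)\in\R\times\R_+$. Moreover, for all $(a,k)\in\mathcal I$ and $A<\infty$,
\[
\sup_{\substack{-A\leq u_1<u_2\leq A\\0\leq t\leq A}}\left|\frac1N\,m^a_k\big(\eta_{\lfloor Nt\rfloor}(Nu_1,Nu_2]\big)-\psi^a_k(u_2,t)+\psi^a_k(u_1,t)\right|\longrightarrow0
\]
in $\mathbf P_N$-probability.
\end{thm}

The second result is about the partial differential equation alone.

\begin{thm}\label{pde}
Let $\rho^0$ be a profile satisfying \eqref{nd}.\\
\textup{(a)} There is at most one weak solution of \eqref{ghd} with initial profile $\rho^0$. If it exists, then it is $(\partial_u\psi,-\partial_t\psi)$, where $\psi$ solves \eqref{flow}.\\
\textup{(b)} It exists if $\ell<\infty$, or if $\rho^0$ vanishes on $(-\infty,0)$.
\end{thm}

We record two consequences, one for the density of balls and one for domain wall initial conditions.

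\begin{cor}\label{balls}
Assume \textup{(B)} and \eqref{init}. If the convergence in probability
\[
\frac1N\#\{x\in(Nu_1,Nu_2]:\eta_{\lfloor Nt\rfloor}(x)\neq0\}\longrightarrow\int_{u_1}^{u_2}\sum_{k}k\rho^1_k(u,t)\,du,\qquad\forall u_1<u_2,
\]
holds for $t=0$, then it holds for all $t\geq0$.
\end{cor}

\begin{cor}\label{wall}
Let the letters $\eta_0(x)$ be independent, with law $\mu_-$ for $x\leq0$ and $\mu_+$ for $x>0$. If $\ell=\infty$, assume that $\mu_-(0)>1/2$ and take the standard trajectory. Then Theorem \ref{main} applies, with $\rho^0$ equal to a constant $\rho_\pm$ on each half-line, and $\rho(u,t)=\hat\rho(u/t)$ for some $\hat\rho$. For each $(a,k)$ there is $\zeta^a_k\in[-\infty,\infty]$ such that, for almost every $\xi$, the vector $(\sigma(\hat\rho(\xi)),\hat\rho(\xi))^a_k$ is a non-negative multiple of
\[
(\sigma(\rho_-),\rho_-)^a_k\quad\text{if }\xi<\zeta^a_k,\qquad\qquad(\sigma(\rho_+),\rho_+)^a_k\quad\text{if }\xi>\zeta^a_k.
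\]
On any interval containing none of the $\zeta^a_k$, $\hat\rho$ is almost everywhere constant. If both $\mu_\pm(0)>1/2$ and the trajectory is standard, then Corollary \ref{balls} applies as well.
\end{cor}

Let us now relate these results to earlier work. Equations of the form \eqref{ghd} arose in the kinetic theory of soliton gases \cite{El}, and the change of coordinates that turns them into free transport is described in \cite{DSY}. Kuniba, Misguich and Pasquier developed GHD for the one-colour BBS in \cite{KMP}. Starting from the ansatz that Corollary \ref{wall} justifies, they computed the heights and positions of the density plateaux that a domain wall generates. In \cite{KMP2} they did the same for a multicolour variant, the complete BBS. The kernel $\kappa$ is that of the thermodynamic Bethe ansatz for the multicolour system \cite{KLO}.

On the rigorous side, the motion of solitons in spatially homogeneous one-colour systems is studied in \cite{FNRW,OSS}. For inhomogeneous data the closest result is \cite{CS}, from which we take the idea of following integrated densities against effective distances. The bibliography of \cite{Doyon} lists a manuscript in preparation entitled \emph{A full-line generalized hydrodynamic limit for the box-ball system with $L^\infty$ initial data}. We have not seen it, but its title suggests an overlap with our case $n=1$. We know of no earlier hydrodynamic limit with $n\geq2$. H\"ubner and Doyon \cite{HD} proved well-posedness for a class of GHD equations by means of a fixed point problem for integrated densities, of which \eqref{flow} is an analogue. They use a contraction argument, which needs a bound on the initial data. Aggarwal and Nicoletti \cite{AN} have recently established the hydrodynamic limit of the Toda lattice at small positive density. In the present article, a maximum principle takes the place of contraction, and for this reason no smallness is required.

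In place of slots we use the Kerov--Kirillov--Reshetikhin (KKR) bijection, a possibility mentioned in \cite{CS}; for $n=1$ the two linearizations are compared in \cite{MSSS}. Formula \eqref{Edef}, which makes the KKR data local, is modelled on Greene's theorem \cite{Greene}. Variational formulae for the level $a=1$ appear in \cite{LLPS} and in \cite{LPS}, and the latter paper conjectures a formula for all levels in terms of cylindric loop Schur functions.

The article is arranged as follows. Section \ref{discsec} contains the combinatorial estimates, and Section \ref{contsec} the maximum principle and the analysis of \eqref{flow}. Theorem \ref{integrated} is proved in Section \ref{hdlsec}. Section \ref{speedsec} relates currents to effective speeds. In Section \ref{pdesec} we prove Theorems \ref{main} and \ref{pde}, and then the corollaries.

\section{Discrete soliton counts and dynamics}\label{discsec}

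\subsection{Energies of a word}

A \emph{chain} is a weakly decreasing subsequence, and an \emph{antichain} is a strictly increasing one. Let $\mathrm{run}(\pi)$ be the number of maximal strictly increasing runs of consecutive terms of $\pi$. The following dual form of \eqref{Edef} is obtained by adapting Frank's proof \cite{Frank} of the Greene--Kleitman theorem.

\begin{lem}\label{dual}
For $a\geq0$ and $k\geq1$,
\begin{equation}\label{Edual}
E^a_k(w)=\max\sum_{i=1}^k\big(|\pi_i|-a\,\mathrm{run}(\pi_i)\big),
\end{equation}
where the maximum is over disjoint, possibly empty, subsequences $\pi_1,\dots,\pi_k$ of $w$.
\end{lem}
\begin{proof}
Take a family as in \eqref{Edual}, with runs $A_1,\dots,A_r$ and union $A$. If a subsequence $\pi$ meets $A_i$ in $q$ positions, then at least $q-1$ ascents of $\pi$ lie within the interval spanned by $A_i$. Each ascent lies within at most $k$ of these intervals, and so $|\pi\cap A|\leq r+k\,\mathrm{asc}(\pi)$. Summing over $a$ disjoint subsequences, we see that the maximum in \eqref{Edef} is at most $|w|-|A|+ar$. This gives `$\geq$'.

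For the converse, let $L=|w|$ and form a network on $\{0,\dots,L\}\times\{0,\dots,n\}$. It has arcs of infinite capacity $(x-1,c)\to(x,c)$ and $(x,c)\to(x,c-1)$ with reward $0$, and $(x,0)\to(x,n)$ with reward $-k$. It also has, for $1\leq x\leq L$, an arc $(x-1,w_x)\to(x,w_x)$ of capacity $1$ and reward $1$. Decomposing integer flows into paths and cycles shows that the maximum in \eqref{Edef} is the largest reward of a flow of value $a$ from $(0,n)$ to $(L,0)$. By linear programming duality and total unimodularity, it equals
\[
a\big(f(L,0)-f(0,n)\big)+\sum_{x=1}^L\big(1-f(x,w_x)+f(x-1,w_x)\big)_+
\]
for some integer-valued $f(x,c)$ that is non-decreasing in $x$, non-increasing in $c$, and satisfies $f(x,0)-f(x,n)\leq k$. Normalise $f(0,n)=0$, and put $r:=f(L,0)$ and $A:=\{x:f(x,w_x)>f(x-1,w_x)\}$. Then $E^a_k(w)=|A|-ar$.

Partition $A$ into the sets $A_i:=\{x\in A:f(x,w_x)=i\}$, $1\leq i\leq r$. If $x<y$ are in $A$ and $w_x\geq w_y$, then $f(y,w_y)>f(y-1,w_y)\geq f(x,w_x)$. So each $A_i$ is an antichain. If $x\in A_i$ and $y\in A_{i'}$ with $i'\geq i+k$, then $x<y$, for otherwise $f(x-1,0)\geq i+k$ while $f(x-1,n)\leq i-1$. Grouping the $A_i$ according to $i$ modulo $k$ therefore gives $k$ disjoint subsequences with union $A$ and at most $r$ runs in total. This gives `$\leq$'.
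\end{proof}

\begin{lem}\label{basic}
For all words $w,w'$ and all $(a,k)\in\mathcal I$, the following hold.\\
\textup{(a)} $0\leq E^a_k(ww')-E^a_k(w)-E^a_k(w')\leq ak$.\\
\textup{(b)} $m^a_k(w)\geq0$, $E^a_k(w)=\sum_i(k\wedge i)m^a_i(w)$ and $\sum_iim^a_i(w)\leq|w|$.\\
\textup{(c)} $\delta_{a1}|w|-\sum_{b=1}^nC_{ab}E^b_k(w)\geq0$.
\end{lem}
\begin{proof}
Cutting subsequences in two creates no ascents, and joining $a$ pairs of them creates at most $a$. This gives (a). By \eqref{Edef}, $k\mapsto E^a_k(w)$ is concave, vanishes at $0$, and takes values in $[0,|w|]$, which gives (b). By \eqref{Edual}, $a\mapsto E^a_k(w)$ is convex. Since $E^0_k(w)=|w|$ and $E^{n+1}_k(w)=0$, this is (c).
\end{proof}

Write $w\sim w'$ if the reversals of $w$ and $w'$ are Knuth equivalent (see \cite{Fulton} for the facts about tableaux used here). This relation is generated by the following moves on three consecutive letters:
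\[
\text{(K1)}\quad zxy\leftrightarrow xzy\quad(x<y\leq z),\qquad\quad\text{(K2)}\quad yzx\leftrightarrow yxz\quad(x\leq y<z).
\]
It preserves the maximal lengths of a chain and of an antichain, which are the lengths of the first row and the first column of the insertion tableau of the reversed word.

\begin{lem}\label{knuth}
Let $w\sim w'$, and suppose that $w$ has no chain longer than $k$, or no antichain longer than $a$. Then $E^a_k(ww'')=E^a_k(w'w'')$ for every word $w''$.
\end{lem}
\begin{proof}
In the first case, there is an optimal family for $ww''$ in \eqref{Edef} each of whose members meets $w$ in a chain. Indeed, if a member has an ascent inside $w$, then deleting its initial weakly decreasing run loses at most $k$ letters and saves an ascent. In the second case we may similarly take an optimal family in \eqref{Edual} each of whose members meets $w$ in an antichain.

By symmetry, it is enough to carry such a family through a single move without lowering its score. The move interchanges $x$ and $z$, so nothing needs to be done unless one member contains both. That member is $\alpha zx\beta$ in the first case and $\alpha xz\beta$ in the second, and it does not contain $y$. We replace it, and also the member $\gamma y\delta$ containing $y$ if there is one, as follows.
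\[
\begin{array}{l|c|c}
&y\text{ unused}&y\text{ used}\\\hline
\text{first case, (K1)}&\alpha zy\beta&\alpha zy\delta,\ \gamma x\beta\\
\text{first case, (K2)}&\alpha yx\beta&\gamma yx\beta,\ \alpha z\delta\\
\text{second case, (K1)}&\alpha xy\beta&\alpha xy\delta,\ \gamma z\beta\\
\text{second case, (K2)}&\alpha yz\beta&\gamma yz\beta,\ \alpha x\delta
\end{array}
\]
The total length is unchanged. The number of ascents does not increase in the first case, nor the number of runs in the second.
\end{proof}

\subsection{Rigged configurations}

A \emph{lattice word} is a word each of whose prefixes contains at least as many letters $c-1$ as letters $c$, for $1\leq c\leq n$. A \emph{rigged configuration} of length $L$ consists, for each level $a\in\{1,\dots,n\}$, of a finite multiset of \emph{strings} $(i,r)$, with length $i\in\N$ and rigging $r\in\Z$, such that $0\leq r\leq p^a_i$. Here the vacancy numbers are
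\[
p^a_k:=\delta_{a1}L-\sum_bC_{ab}Q^b_k,\qquad Q^a_k:=\sum_i(k\wedge i)s^a_i,
\]
and $s^a_i$ is the number of strings of level $a$ and length $i$. A string is \emph{singular} if $r=p^a_i$. We quote three results.

\smallskip\noindent
\textbf{(R1)} \emph{The KKR bijection} (\cite{KKR}; see \cite[Appendix C]{KSY}). Lattice words of length $L$ correspond bijectively to rigged configurations of length $L$. The image of a word is built by reading it from left to right. The letter $0$ changes no string. For a letter $c\geq1$, set $i_{c+1}=\infty$ and, for $a=c,\dots,1$, select a longest singular string of level $a$ among those of length at most $i_{a+1}$. Let $i_a$ be its length; if there is none, select a new string of length $i_a=0$. Then lengthen each selected string by one, and give it the rigging that makes it singular in the new configuration. The other strings are unchanged.

\smallskip\noindent
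\textbf{(R2)} \emph{Linearization} (\cite[Proposition 2.6]{KOSTY}; see \cite[Proposition 3.5]{KSY}). Suppose that a carrier of capacity $\ell$ enters a lattice word empty and leaves it empty. Then the new word is a lattice word, and its rigged configuration is obtained by adding $i\wedge\ell$ to the rigging of each string $(i,r)$ of level $1$.

\smallskip\noindent
\textbf{(R3)} \emph{Energy formula} (\cite[Propositions 2.2 and 4.1]{Sak}). Consider semistandard tableaux of rectangular shape $(k^a)$ with entries in $\{0,\dots,n\}$. Let $\mathsf w(b)$ be the word obtained by reading the rows of such a tableau $b$ from right to left, beginning with the top row. For each $b$ and each letter $c$ there is a unique pair $(c',b')$ with $\mathsf w(b)c\sim c'\mathsf w(b')$. Put $h(b,c)=1$ if row insertion of $c'$ into $b'$ gives the shape $(k^a,1)$, and $h(b,c)=0$ if it gives $(k+1,k^{a-1})$. Let $b_0$ be the tableau with $\mathsf w(b_0)=0^k1^k\cdots(a-1)^k$. Given a lattice word $w$, let $b_x$ be the tableau $b'$ obtained from $(b_{x-1},w_x)$. Then $Q^a_k(w)=\sum_xh(b_{x-1},w_x)$.
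\smallskip

Since $i_1\leq\dots\leq i_c$ in (R1), the increments caused by reading a letter $c$ satisfy
\begin{equation}\label{incr}
\mathbf 1_{\{c\neq0\}}\geq\Delta Q^1_k\geq\Delta Q^2_k\geq\dots\geq0,
\end{equation}
where we set $Q^{n+1}_k:=0$. Also, $\sum_iis^1_i$ is the number of balls.

\begin{prop}\label{greene}
For a lattice word $w$ and $(a,k)\in\mathcal I$, it holds that $Q^a_k(w)=E^a_k(\mathsf w(b_0)w)$. Consequently, whenever $ww'$ is a lattice word,
\begin{equation}\label{local}
0\leq Q^a_k(ww')-Q^a_k(w)-E^a_k(w')\leq ak.
\end{equation}
\end{prop}
\begin{proof}
In the notation of (R3), we claim that for every word $w''$,
\begin{equation}\label{step}
E^a_k(\mathsf w(b)\,c\,w'')=h(b,c)+E^a_k(\mathsf w(b')\,w'').
\end{equation}
Let $d$ be the top right entry of $b'$.

Suppose $h(b,c)=0$, so that $c'\geq d$. The word $\mathsf w(b)c$ has no antichain longer than $a$, and by Lemma \ref{knuth} we may replace it by $c'\mathsf w(b')$. The first $k+1$ letters of the latter word form a chain. Take an optimal family in \eqref{Edual} whose members meet $c'\mathsf w(b')$ in antichains. Each of the $k$ members uses at most one of these $k+1$ letters. So if $c'$ is used, it can be exchanged for an unused one, which is no larger, and this creates no new run. Thus deleting $c'$ does not change $E^a_k$.

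Suppose $h(b,c)=1$, so that $c'<d$. Let $\mathsf w^*\sim\mathsf w(b')$ be the word obtained by reading the columns of $b'$ downwards, beginning with the rightmost. Neither $\mathsf w(b)c$ nor $\mathsf w(b')$ has a chain longer than $k$, so we may replace them by $c'\mathsf w^*$ and $\mathsf w^*$. The first $a+1$ letters of $c'\mathsf w^*$ form an antichain. Take an optimal family in \eqref{Edef} whose members meet $c'\mathsf w^*$ in chains. If $c'$ is used, it can be exchanged for an unused, larger letter of that antichain, and this creates no ascent. Thus deleting $c'$ does not change the maximum in \eqref{Edef}, and lowers $E^a_k$ by one.

This proves \eqref{step}. We iterate it, noting that $E^a_k(\mathsf w(b))=0$ because $\mathsf w(b)$ is a union of $a$ chains. The first assertion then follows from (R3), and the second from Lemma \ref{basic}(a).
\end{proof}

\begin{rem}\label{tsrem}
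Let $n=1$, and let $\eta$ be supported on $\N$, with Takahashi--Satsuma solitons of size at most $I$, as in \cite{CS}. For $k\leq I$, the number of these that have size $k$ and start in $(0,x]$ differs from $m^1_k(\eta(0,x])$ by at most a constant depending on $I$. Indeed, the Takahashi--Satsuma algorithm works from left to right, and the letters still unmatched at $x$ form at most $I$ runs of length at most $I$. So erasing the balls beyond $x$ alters the count by at most $I^2$. For a finite configuration preceded by enough zeros the count equals $s^1_k$, since both are conserved and they agree once the solitons have separated. Now apply \eqref{local}. The same argument shows that $m^1_k(\eta(0,x])$ is bounded in $x$ for $k>I$.
\end{rem}

\subsection{Box-ball system dynamics}

By a \emph{lattice trajectory} we mean a trajectory with finitely many balls for which there is a site $x_0$ such that all boxes and carriers at sites $x\leq x_0$ are empty, and $\eta_0(x_0,x]$ is a lattice word for all $x\geq x_0$. By (R2), each $\eta_t(x_0,x]$ is then a lattice word. We write $Q^a_k(x,t)$, $s^a_k(x,t)$ and $p^a_k(x,t)$ for the data of its rigged configuration, and define the effective distance
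\[
z^a_k(x,t):=p^a_k(x,t)-v^a_kt.
\]
Part (c) of the next result is the central estimate. It says that $s^a_k$ and $z^a_k$ order the points of space-time in almost the same way.

\begin{prop}\label{order}
For a lattice trajectory, $(a,k)\in\mathcal I$, sites $x,x'\geq x_0$ and times $t,t'$, the following hold.\\
\textup{(a)} $0\leq Q^a_k(x+1,t)-Q^a_k(x,t)\leq1$.\\
\textup{(b)} $0\leq Q^a_k(x,t)-Q^a_k(x,t+1)\leq(ak)\wedge|W(x,t)|$.\\
\textup{(c)} If $s^a_k(x,t)>s^a_k(x',t')+2nk$, then $z^a_k(x,t)\geq z^a_k(x',t')-2nk$.
\end{prop}
\begin{proof}
Part (a) is contained in \eqref{incr}. For (b), append $|W(x,t)|$ zeros to $\eta_t(x_0,x]$. One pass turns this word into $\eta_{t+1}(x_0,x]\,w'$, where $w'$ lists the balls of $W(x,t)$ in weakly decreasing order. Neither operation changes $Q^a_k$. Since $E^a_k(w')=0$, the bounds follow from \eqref{incr} and \eqref{local}.

For (c), we drop the indices $a,k$. By \eqref{local} and Lemma \ref{basic}(b,c),
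\begin{equation}\label{almost}
s(y',t)\geq s(y,t)-2nk,\qquad z(y',t)\geq z(y,t)-2nk,\qquad\text{for }y'\geq y.
\end{equation}
List in non-decreasing order the riggings of the strings of level $a$ and length $k$ of $\eta_t(x_0,y]$, and subtract $v^a_kt$ from each. This list has $s(y,t)$ entries, all at most $z(y,t)$. By (R1), passing from $y-1$ to $y$ either leaves the list alone, or removes its last entry, or appends the entry $z(y,t)$. For large $y$ it is a fixed list $r_1\leq r_2\leq\cdots$, and by (R2) this final list does not depend on $t$.

Let $i:=s(x',t')+1$. At time $t$, by the hypothesis and \eqref{almost}, the list has at least $i$ entries at every site from $x$ onwards. Its $i$th entry is thus never removed, and so $r_i$ exists and $r_i\leq z(x,t)$. At time $t'$, the entry $r_i$ must be appended at some site $y>x'$. Hence $r_i=z(y,t')\geq z(x',t')-2nk$.
\end{proof}

Under (B) we will also need to bound the flux carried by large solitons. For $k\in\Z_+$, let
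\[
R_k(x,t):=\sum_i(i-k)_+s^1_i(x,t).
\]
This is the number of balls in $\eta_t(x_0,x]$ minus $Q^1_k(x,t)$. By \eqref{incr} and Proposition \ref{order}(b), it is non-decreasing in $x$ and non-increasing in $t$. Moreover, $R_0(x,0)-R_0(x,T)=\sum_{t<T}|W(x,t)|$.

Observe that $D$ increases by one at a ball, and decreases by one at an empty box unless it is already zero. The load of a carrier increases by at most one at a ball, and behaves like $D$ at an empty box. So a carrier of any capacity that starts empty satisfies $|W|\leq D$ thereafter.

\begin{lem}\label{flux}
Consider a lattice trajectory, and let $S$ and $D$ be those of $\eta_0$.\\
\textup{(a)} If reading $\eta_0(y)$ in \textup{(R1)} lengthens a string of level $1$ to length $i$, then $i\leq D(y)$.\\
\textup{(b)} For $x\geq x_0$ and $k,T\in\Z_+$,
\[
R_k(x,0)-R_k(x,T)\leq\sum_{y\leq x}(D(y)-k)_+\mathbf 1_{\{S(x)-S(y)\leq TD(y)\}}.
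\]
\end{lem}
\begin{proof}
(a) The string has rigging $p^1_i(y,0)$. Append $D(y)$ zeros to $\eta_0(x_0,y]$, and apply (R2) with a carrier of infinite capacity. The new rigging is $p^1_i(y,0)+i$, and it cannot exceed the new vacancy number $p^1_i(y,0)+D(y)$.

(b) The balls to the right of $x$ do not affect either side, so we erase them from $\eta_0$. By (R2), the strings $(i,r)$ of level $1$ of $\eta_0(x_0,x]$ then correspond to the strings $(i,r+T(i\wedge\ell))$ of the whole of $\eta_T$. Call such a string \emph{late} if, in reading $\eta_T$, it is last lengthened at a site $x'>x$. The others are already strings of $\eta_T(x_0,x]$. So the left-hand side is at most the sum of $(i-k)_+$ over the late strings.

By \eqref{incr}, $2Q^1_i-Q^2_i$ is non-decreasing along a word, and its final value for $\eta_T$ equals its value for $\eta_0(x_0,x]$. A late string therefore satisfies
\[
r+Ti\geq p^1_i(x',T)\geq p^1_i(x,0).
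\]
Let $y\leq x$ be the site at which $(i,r)$ is last lengthened in reading $\eta_0$. Then $r=p^1_i(y,0)$ and $i\leq D(y)$. By \eqref{incr} again, $p^1_i$ gains one at each empty box and loses at most one at each ball. Hence
\[
S(x)-S(y)\leq p^1_i(x,0)-r\leq Ti\leq TD(y).
\]
Different strings have different sites $y$, and the result follows.
\end{proof}

\section{Continuous soliton counts and dynamics}\label{contsec}

\subsection{A maximum principle}

For arrays $X$ and $Z$, define
\[
\cL(X,Z)^a_k:=\big(2X^a_k-X^{a-1}_k-X^{a+1}_k\big)+\big(2Z^a_k-Z^a_{k-1}-Z^a_{k+1}\big),
\]
with the conventions $X^0_k=X^{n+1}_k=Z^a_0=0$. Let $e$ be any array, with $e^a_0:=0$, and for $u,t\in\R$ put
\begin{equation}\label{XZ}
X^a_k=2e^a_k-e^a_{k-1}-e^a_{k+1},\qquad Z^a_k=\delta_{a1}u-v^a_kt-\sum_bC_{ab}e^b_k.
\end{equation}
Second differences in $a$ and in $k$ commute, so $e$ cancels and
\begin{equation}\label{source}
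\cL(X,Z)^a_k=\delta_{a1}(u\delta_{k1}-t\delta_{k\ell}),
\end{equation}
where $\delta_{k\infty}=0$. In particular, \eqref{source} holds whenever $X$ is summable and $Z^a_k=\delta_{a1}u-v^a_kt-(\kappa X)^a_k$, as one sees by taking $e^a_k=\sum_i(k\wedge i)X^a_i$. In that case $(\kappa X)^a_k=o(k)$ as $k\to\infty$, by dominated convergence. We write $X^-:=\max\{-X,0\}$.

\begin{lem}\label{mp}
Let $X$ and $Z$ be arrays.\\
\textup{(a)} If $X,Z\geq0$, $\cL(X,Z)\leq0$ and $Z^a_k=o(k)$, then $X=Z=0$.\\
\textup{(b)} If $XZ\geq0$, then $\cL(X^-,Z^-)\leq0$ at each index at which $\cL(X,Z)\geq0$.\\
\textup{(c)} If $XZ\geq0$, $\cL(X,Z)\geq0$ and $(Z^-)^a_k=o(k)$, then $X,Z\geq0$.\\
\textup{(d)} If $X$ is summable and $X\cdot\kappa X\leq0$ entrywise, then $X=0$.
\end{lem}
\begin{proof}
(a) Let $\theta:=\pi/(n+1)$, $\bar X_k:=\sum_a\sin(a\theta)X^a_k$ and $\bar Z_k:=\sum_a\sin(a\theta)Z^a_k$. Summation by parts in $a$ gives
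\[
0\leq(2-2\cos\theta)\bar X_k\leq\bar Z_{k-1}-2\bar Z_k+\bar Z_{k+1}.
\]
So $\bar Z$ is non-negative and convex, with $\bar Z_0=0$ and $\bar Z_k=o(k)$. It must vanish, and then so does $\bar X$.

(b) At such an index, $2(X+Z)^a_k\geq X^{a-1}_k+X^{a+1}_k+Z^a_{k-1}+Z^a_{k+1}$. Take negative parts. The negative part is subadditive, and $(X+Z)^-=X^-+Z^-$ because $XZ\geq0$.

Part (c) follows from (a) and (b). For (d), apply (c) to $\pm(X,-\kappa X)$, using \eqref{source} with $u=t=0$.
\end{proof}

\subsection{Ordered evolutions}

Two points of $\R^2$ are \emph{comparable} if one is at least the other in both coordinates. Note that comparable points with the same coordinate sum are equal.

\begin{df}\label{ordered}
An \emph{ordered evolution} of $\rho^0$ is a family of summable arrays $\psi(u,t)$, $(u,t)\in\R\times\R_+$, with $\psi(\cdot,0)=\psi^0$, such that $\psi^a_k$ and
\[
\phi^a_k(u,t):=\delta_{a1}u-v^a_kt-(\kappa\psi(u,t))^a_k
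\]
have the following properties for each $(a,k)\in\mathcal I$.\\
(O1) Both are non-decreasing in $u$ and non-increasing in $t$.\\
(O2) Any two values of $(\phi^a_k,\psi^a_k)$ are comparable.
\end{df}

\begin{prop}\label{unique}
For any profile and any $(u,t)$, \eqref{flow} has at most one summable solution. If \eqref{nd} holds, then every ordered evolution of $\rho^0$ solves \eqref{flow}.
\end{prop}
\begin{proof}
Any two points of $\Gamma^a_k$ are comparable. So the difference $X$ of two solutions satisfies $X\cdot\kappa X\leq0$, and it vanishes by Lemma \ref{mp}(d).

Now let $\psi$ be an ordered evolution, and fix $(u,t)$. The main point is that $(\phi,\psi)^a_k(u,t)$ does not lie beyond the lower end of $\Gamma^a_k$. For $u'\leq u$, put
\[
X:=\psi(u,t)-\psi^0(u'),\qquad Z:=\phi(u,t)-\phi^0(u').
\]
Then $XZ\geq0$ by (O2). As $u'\downarrow-\infty$, the arrays $X^-$ and $Z^-$ decrease to limits $X_*,Z_*\geq0$. At the indices $(1,k)$ that appear in \eqref{nd} we have $X+Z\to\infty$, and so $X_*=Z_*=0$ there; in particular, $\cL(X_*,Z_*)\leq0$ there. At every other index, \eqref{source} gives $\cL(X,Z)=\delta_{a1}\delta_{k1}(u-u')\geq0$, and so $\cL(X_*,Z_*)\leq0$ by Lemma \ref{mp}(b). Furthermore,
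\[
Z^a_k\geq\phi^a_k(u,t)-\phi^a_k(u,0)=-v^a_kt+o(k).
\]
This shows that $(Z_*)^a_k=o(k)$ unless $a=1$ and $\ell=\infty$, in which case we already know that $(Z_*)^1_k=0$. Lemma \ref{mp}(a) now gives $X_*=Z_*=0$.

Together with (O1), this yields, for each index,
\[
\inf_{u'}(\phi^0+\psi^0)^a_k(u')\leq(\phi+\psi)^a_k(u,t)\leq(\phi^0+\psi^0)^a_k(u).
\]
Since $(\phi^0)^a_k$ and $(\psi^0)^a_k$ are continuous and non-decreasing, some point of the closed set $\Gamma^a_k$ has coordinate sum $(\phi+\psi)^a_k(u,t)$. By (O2), it is comparable with $(\phi,\psi)^a_k(u,t)$, and hence equal to it.
\end{proof}

\section{Hydrodynamic limit for integrated densities}\label{hdlsec}

\subsection{Reduction to lattice trajectories}

\begin{lem}\label{standard}
Let $\eta_0$ be as in \textup{(B)}. Almost surely, it has a unique standard trajectory. On any bounded set of space-time, this agrees with the standard trajectory of $\eta_0\mathbf 1_{[-L,L]}$ for all large $L$.
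\end{lem}
\begin{proof}
Call a family of configurations \emph{tame} if there is a non-decreasing function $\varepsilon(r)=o(r)$ such that all its members satisfy
\[
D(y)\leq\varepsilon(|y|),\qquad S(y)\leq-\delta|y|+\varepsilon(|y|),\qquad\forall y\leq0.
\]
Erasing balls decreases $D(y)$ and $S(y)$ for $y\leq0$. So, by the Borel--Cantelli lemma, $\eta_0$ and its truncations almost surely form a tame family.

For a member of a tame family, the supremum defining $D(x)$ is attained, at a zero of $D$ whose distance from $x$ is bounded uniformly over the family. A carrier started empty at one zero of $D$ is empty at all later ones. There is therefore a unique carrier process with $|W|\leq D$, and $W(x)$ is determined by the configuration on a finite window that is the same for the whole family.

It remains to check that one pass gives another tame family, for then the lemma follows by induction on time. By conservation of balls, the new path $S'$ satisfies
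\[
S'(y)-S'(x)=S(y)-S(x)+2|W(y)|-2|W(x)|.
\]
Hence $S'(y)\leq-\delta|y|+3\varepsilon(|y|)$ for $y\leq0$. For $x\leq0$ we have $S'(x)\geq-|x|$, so the supremum defining $D'(x)$ is attained at some $y$ with $|y|\leq c(1+|x|)$, where $c$ depends only on $\delta$ and $\varepsilon$. Thus $D'(x)\leq D(x)+2D(y)\leq3\varepsilon(c(1+|x|))$.
\end{proof}

Under (B), for $k\in\Z_+$ and $A\geq0$, put
\[
\Psi_k(A):=\sum_{y\leq0}(D(y)-k)_+\mathbf 1_{\{|y|\leq AD(y)\}}.
\]
The expectation of the term $y$ is at most a constant times $\max\{k,1,|y|/A\}^{1-p}$. Summing over $y$, we obtain a constant $c$, independent of $N$, $k$ and $A\geq1$, such that
\begin{equation}\label{Psi}
\mathbf E_N[\Psi_k(A)]\leq cA(k\vee1)^{2-p}.
\end{equation}

\begin{lem}\label{model}
Let $M\in\N$. Under \textup{(A)} or \textup{(B)}, there is almost surely a lattice trajectory with $x_0<-M$ that agrees with the given trajectory for $|x|\leq M$ and $t\leq M$. Under \textup{(B)}, it can be chosen so that, for $-M\leq x\leq0$, $T\leq M$ and $k\in\Z_+$,
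\begin{equation}\label{tail}
R_k(x,0)-R_k(x,T)\leq\Psi_k\big(Y+(T+|x|)/\delta\big).
\end{equation}
\end{lem}
\begin{proof}
We first reduce to finitely many balls, with empty carriers far to the left. Under (B), use Lemma \ref{standard}. Under (A), erase the balls of $\eta_0$ to the right of $M$, and rebuild the trajectory on $x\leq x_1:=-M-1$ as follows. The local rule is invertible: a carrier moving leftwards over a letter $c'$ puts down its smallest letter exceeding $c'$, or its smallest letter if there is none, and picks up $c'$. Let $\eta_{M+1}$ be empty on $x\leq x_1$. For $t=M,\dots,0$, define $\eta_t$ on $x\leq x_1$ by moving the given carrier $W(x_1,t)$ leftwards over $\eta_{t+1}$. This carrier loses a ball at each empty box until it is empty. By induction, each $\eta_t$ has finitely many balls and each carrier is eventually empty.

Let $q$ be the number of balls. Similarly to \cite{KSY}, we place the word $0^{(n+1)q}1^{nq}\cdots n^q$ far to the left of all of them, which gives a lattice trajectory. If the gap is long enough, then the new balls do not reach the old ones, or the site $x_1$, by time $M+1$.

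For \eqref{tail}, apply Lemma \ref{flux}(b). If the gap is long enough, then the sites at which the new word has changed $D$ contribute nothing, since $S(x)-S(y)>MD(y)$ at those sites. Truncation decreases $D(y)$ and increases $S(x)-S(y)$. So the bound holds with the $S$ and $D$ of the original configuration. For a non-zero term we have $D(y)\geq1$, and either $|y|\leq Y$ or $\delta|y|\leq-S(y)\leq TD(y)+|x|$. This gives \eqref{tail}.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{integrated}]
The bound $\sum_iim^a_i(w)\leq|w|$ of Lemma \ref{basic}(b) allows us to sum \eqref{init}, so that
\begin{equation}\label{initE}
\frac1NE^a_k\big(\eta_0(Nu_1,Nu_2]\big)\longrightarrow\sum_i(k\wedge i)\big(\psi^0(u_2)-\psi^0(u_1)\big)^a_i
\end{equation}
in probability. We note that (B) implies \eqref{nd}. Indeed, the zeros of a word form a chain, so $E^1_k$ is at most the number of balls. For $u<0$ and $w=\eta_0(Nu,0]$ this gives $|w|-2E^1_k(w)+E^2_k(w)\geq-S(\lfloor Nu\rfloor)$. By \eqref{initE} and the tightness of $Y/N$, it follows that $\int_u^0\sigma^1_k(\rho^0)\geq\delta|u|$ when $|u|$ is large.

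Take the lattice trajectory of Lemma \ref{model} with $M=N^2$. (There are countably many candidates, so the choice can be made measurably.) For $(u,t)\in[-N,N]\times[0,N]$ with $Nu,Nt\in\Z$, define the array
\[
e^N(u,t):=N^{-1}\big(Q(Nu,Nt)-Q(0,0)\big).
\]
Interpolate bilinearly, and extend to $\R\times\R_+$ by projecting onto the rectangle. By Proposition \ref{order}(a,b), the entry $(a,k)$ is $1$-Lipschitz in $u$ and $ak$-Lipschitz in $t$, and it vanishes at the origin. The laws of $e^N$ are thus tight for the topology of entrywise locally uniform convergence. Let $e$ be a subsequential limit in distribution, and let $\psi(u,t)$ and $\phi(u,t)$ be the arrays $X$ and $Z$ that \eqref{XZ} associates with $e(u,t)$. Almost surely, they have the following three properties.

Firstly, $\psi(\cdot,0)=\psi^0$, by \eqref{local} and \eqref{initE}. Secondly, Proposition \ref{order}(c) shows that $\psi^a_k(u,t)>\psi^a_k(u',t')$ implies $\phi^a_k(u,t)\geq\phi^a_k(u',t')$, which is (O2). Thirdly,
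\begin{equation}\label{bounded}
\sup_{(a,k)}|e^a_k(u,t)|<\infty\qquad\text{for all }(u,t).
\end{equation}
To see this, fix $t_0\in\N$. For $t\leq t_0\leq N$, Proposition \ref{order}(a,b) bounds every entry of $|e^N(u,t)|$ by $|u|+F_N$, where $F_N:=N^{-1}\sum_{t'<Nt_0}|W(0,t')|$. Under (A) we have $F_N\leq\ell t_0$. Under (B), $F_N$ is tight, by \eqref{Psi} and \eqref{tail} with $k=0$. For each $K$, the condition that $|e^a_k(u,t)|\leq|u|+K$ for all $a,k,u$ and all $t\leq t_0$ is closed. So \eqref{bounded} follows from the portmanteau theorem.

Now let $u\geq u'$ and $t\leq t'$, and consider the increments $X:=\psi(u,t)-\psi(u',t')$ and $Z:=\phi(u,t)-\phi(u',t')$. We have $XZ\geq0$ by (O2), and $\cL(X,Z)\geq0$ by \eqref{source}, while $Z^-$ is bounded by \eqref{bounded}. Lemma \ref{mp}(c) gives $X,Z\geq0$, which is (O1). In particular, $k\mapsto e^a_k(u,t)-e^a_k(u',t')$ is concave. Being bounded and zero at $k=0$, it equals $\sum_i(k\wedge i)X^a_i$, and $X$ is summable. Applying this between $(0,0)$ and $(u,0)$, and between $(u,0)$ and $(u,t)$, we find that $\psi(u,t)$ is summable and
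\begin{equation}\label{esum}
e^a_k(u,t)=\sum_i(k\wedge i)\psi^a_i(u,t).
\end{equation}
Hence $\phi$ is as in Definition \ref{ordered}, and $\psi$ is an ordered evolution of $\rho^0$.

By Proposition \ref{unique}, $\psi$ is the unique summable solution of \eqref{flow}. By \eqref{esum}, $e$ is then deterministic and independent of the subsequence, and so $e^N\to e$ in probability. Finally, by \eqref{local}, $N^{-1}E^a_k(\eta_{\lfloor Nt\rfloor}(Nu_1,Nu_2])$ differs from the entry $(a,k)$ of $e^N(u_2,t)-e^N(u_1,t)$ by $O(1/N)$, uniformly on bounded sets. Taking second differences in $k$ completes the proof.
\end{proof}

\section{Currents and effective speeds}\label{speedsec}

Here we check that Definition \ref{weakdef}(ii) expresses the second equation of \eqref{ghd}.

\begin{lem}\label{speeds}
Let $\rho$ be admissible, and suppose that all entries of $\rho+\sigma$ are positive. There is at most one array $v^{\mathrm{eff}}$ such that $\rho v^{\mathrm{eff}}$ is summable and $\sigma v^{\mathrm{eff}}=v-\kappa(\rho v^{\mathrm{eff}})$. Moreover, for a summable array $J$ and $\tilde J:=v-\kappa J$, the following are equivalent.\\
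\textup{(i)} $J=\rho v^{\mathrm{eff}}$ for such an array $v^{\mathrm{eff}}$.\\
\textup{(ii)} $J\geq0$, $\tilde J\geq0$ and $\sigma J=\rho\tilde J$.
\end{lem}
\begin{proof}
If $d$ is the difference of two solutions, then $X:=\rho d$ satisfies $X\cdot\kappa X=-\rho\sigma d^2\leq0$. By Lemma \ref{mp}(d), $\rho d=0$. Then $\sigma d=-\kappa X=0$ as well, and so $d=0$.

Under (i) we have $\tilde J=\sigma v^{\mathrm{eff}}$, and hence $\sigma J=\rho\tilde J$ and $J\tilde J\geq0$. Also $\cL(J,\tilde J)\geq0$, by \eqref{source} with $(u,t)=(0,-1)$, and $(\tilde J^-)^a_k=o(k)$. So Lemma \ref{mp}(c) gives (ii). Under (ii), the array $v^{\mathrm{eff}}:=(J+\tilde J)/(\rho+\sigma)$ satisfies $\rho v^{\mathrm{eff}}=J$ and $\sigma v^{\mathrm{eff}}=\tilde J$.
\end{proof}

\begin{rem}\label{classical}
The classical solution in \cite[Theorem 1.1]{CS} has $\sigma>0$ and vanishes at $u=0$. Extend it by zero to $u<0$ and to the sizes that are absent, defining the speeds of those sizes by \eqref{ghd}. By Lemma \ref{speeds}, the result is a weak solution.
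\end{rem}

\section{The partial differential equation}\label{pdesec}

\subsection{Weak solutions are ordered}

The following argument is in the spirit of the passage to Lagrangian coordinates for weak solutions in gas dynamics \cite{Wagner}.

\begin{proof}[Proof of Theorem \ref{pde}\textup{(a)}]
Let $(\rho,J)$ be a weak solution. By Definition \ref{weakdef}(i,iii), there are locally Lipschitz functions $\psi^a_k$ with $\nabla\psi=(\rho,-J)$ and $\psi(\cdot,0)=\psi^0$. Each is monotone in both variables and vanishes at the origin. By (i) and monotone convergence, $\psi(u,t)$ is therefore summable, and the functions $\phi^a_k$ of Definition \ref{ordered} are locally Lipschitz, with $\nabla\phi=(\sigma,-\tilde J)$. Thus (O1) holds, and by Proposition \ref{unique} it remains only to prove (O2).

Fix an index, which we drop from the notation, and a rectangle $[u_1,u_2]\times[t_1,t_2]$. In view of (O1), we need only compare the corners $(u_1,t_1)$ and $(u_2,t_2)$. Put $\omega:=\phi+\psi$. Along each of the two boundary paths from $(u_1,t_2)$ to $(u_2,t_1)$, both $\phi$ and $\psi$ are non-decreasing. So $\psi=f_1(\omega)$ on one path and $\psi=f_2(\omega)$ on the other, where $f_1$ and $f_2$ are $1$-Lipschitz functions on the same interval $[\omega(u_1,t_2),\omega(u_2,t_1)]$. Moreover, $f_i(r)$ and $r-f_i(r)$ are non-decreasing in $r$.

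Green's formula holds for Lipschitz functions, by mollification. For $\chi\in C^1(\R)$, it gives
\[
\pm\int(f_1-f_2)\chi'\,dr=\oint\psi\,d\chi(\omega)=\iint\chi'(\omega)\big(\partial_u\psi\,\partial_t\phi-\partial_t\psi\,\partial_u\phi\big)\,du\,dt .
\]
The last bracket equals $\sigma J-\rho\tilde J=0$. Hence $f_1=f_2$. The values of $(\phi,\psi)$ at the two corners thus lie on one monotone curve $r\mapsto(r-f_1(r),f_1(r))$, and so they are comparable.
\end{proof}

\subsection{Derivation of the equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi$ and $\phi$ be as in the proof of Theorem \ref{integrated}. Their entries are Lipschitz, and so is $\sum_k\psi^a_k=e^a_1$. By (O1), the arrays $\rho:=\partial_u\psi$ and $J:=-\partial_t\psi$ are non-negative, and so they have bounded sums. Thus Definition \ref{weakdef}(i) holds, and (iii) follows on integrating by parts. By monotone convergence, $\nabla\phi=(\sigma(\rho),-\tilde J)$ almost everywhere, and so $\sigma(\rho),\tilde J\geq0$ by (O1).

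At an interior point at which $\psi^a_k$ and $\phi^a_k$ are differentiable, (O2) gives $(\nabla\psi^a_k\cdot\xi)(\nabla\phi^a_k\cdot\xi)\geq0$ for all $\xi\in\R^2$. The two gradients must then be linearly dependent, which means that $\sigma J=\rho\tilde J$. So $(\rho,J)$ is a weak solution. We have seen that \eqref{nd} holds under either (A) or (B), and so uniqueness follows from Theorem \ref{pde}(a). The convergence is given by Theorem \ref{integrated}.
\end{proof}

\begin{lem}\label{realise}
For every profile $\rho^0$ there are deterministic configurations satisfying \eqref{init}. If $\rho^0$ vanishes on $(-\infty,0)$, then they can be taken empty on $x\leq0$.
\end{lem}
\begin{proof}
Let $\rho$ be admissible and $K\in\N$. Define $\rho'$ by moving the mass of all sizes above $K$ to size $K$. Then $\sum_i(k\wedge i)(\rho')^a_i=\sum_i(k\wedge K\wedge i)\rho^a_i$, and so $\rho'$ is admissible. The admissible arrays supported on sizes at most $K$ form a rational polytope, so $\rho'$ can be approximated by a rational one $\rho''$. Let $L$ be a large common denominator. Taking $s=L\rho''$ and all riggings equal to zero defines a rigged configuration of length $L$, and hence, by (R1), a lattice word. By \eqref{local} and Lemma \ref{basic}(a), we can choose $\rho''$ and $L$ so that all long segments $w$ of the periodic repetition of this word satisfy
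\[
\Big|\,|w|^{-1}E^a_k(w)-\sum_i(k\wedge i)\rho^a_i\Big|\leq K^{-1},\qquad k\leq K.
\]
Now divide $[-K,K]$ into intervals of length $1/K$. The average of $\rho^0$ over each is admissible, and we fill the corresponding sites with the periodic word just constructed, or with zeros if the average vanishes. Letting $K\to\infty$ slowly enough with $N$, and using Lemma \ref{basic}(a) once more, gives \eqref{init}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pde}\textup{(b)}]
Apply Theorem \ref{main} to the configurations of Lemma \ref{realise}, using (A) in the first case and (B) in the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{balls}]
We use the lattice trajectory from the proof of Theorem \ref{integrated}. Put $x_i:=\lfloor Nu_i\rfloor$ and $T:=\lfloor Nt\rfloor$. The number of balls in $\eta_T(x_1,x_2]$ is the increment of $Q^1_k(\cdot,T)+R_k(\cdot,T)$ between $x_1$ and $x_2$. Divided by $N$, the increment of $Q^1_k$ converges to $\int_{u_1}^{u_2}\sum_i(k\wedge i)\rho^1_i(u,t)\,du$, which tends to the desired limit as $k\to\infty$.

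To bound the increment of $R_k$ we may enlarge the interval so that $u_1\leq0$. By the monotonicity of $R_k$,
\[
0\leq R_k(x_2,T)-R_k(x_1,T)\leq\big[R_k(x_2,0)-R_k(x_1,0)\big]+\big[R_k(x_1,0)-R_k(x_1,T)\big].
\]
By the hypothesis at $t=0$, the first bracket divided by $N$ converges to $\int_{u_1}^{u_2}\sum_i(i-k)_+(\rho^0)^1_i\,du$, which vanishes as $k\to\infty$. By \eqref{Psi} and \eqref{tail}, the second bracket divided by $N$ tends to zero in probability as $k\to\infty$, uniformly in large $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wall}]
By Lemma \ref{basic}(a) and the subadditive ergodic theorem, $|w|^{-1}E^a_k(w)$ converges to a constant for long words of independent, identically distributed letters. By Lemma \ref{basic}, this gives \eqref{init}, with admissible constants $\rho_\pm$.

If $\mu_-(0)>1/2$, then $D(y)$ has the same exponentially decaying law for all $y\leq0$, and $Y<\infty$ for small $\delta$ by the law of large numbers. So the standard trajectory satisfies (B). If $\ell<\infty$, let $P(w):=|w|-2E^1_\ell(w)+E^2_\ell(w)$. By Lemma \ref{basic}, $P\geq0$ and $P(ww')\geq P(w)+P(w')-2\ell$, and $P(w)=|w|$ for a constant word. Divide a word into blocks of length $4\ell+1$, and cut it at the ends of those blocks that are constant. This shows that $P$ is at least the number of constant blocks. These have positive frequency, so $\sigma^1_\ell(\rho_-)>0$ and (A) holds.

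The set $\Gamma^a_k$ is the union of the rays from the origin generated by $-(\sigma(\rho_-),\rho_-)^a_k$ and $(\sigma(\rho_+),\rho_+)^a_k$. It is invariant under dilations, and so uniqueness in \eqref{flow} gives $\psi(u,t)=t\psi(u/t,1)$. Put $\hat\rho:=\partial_u\psi(\cdot,1)$ and
\[
\zeta^a_k:=\sup\{\xi:(\phi+\psi)^a_k(\xi,1)<0\}.
\]
Then $(\phi,\psi)^a_k(\xi,1)$ lies on the first ray for $\xi<\zeta^a_k$, and on the second for $\xi>\zeta^a_k$. Differentiating in $\xi$ gives the claimed proportionality.

For almost all $\xi,\xi'$ in an interval that contains no $\zeta^a_k$, the vectors $(\sigma(\hat\rho),\hat\rho)^a_k$ at $\xi$ and at $\xi'$ are multiples of a single vector in $\R_+^2$, and hence comparable. Thus $X:=\hat\rho(\xi)-\hat\rho(\xi')$ satisfies $X\cdot\kappa X\leq0$, and $X=0$ by Lemma \ref{mp}(d).

Finally, suppose that $\mu_\pm(0)>1/2$. By Lemma \ref{flux}(a), $R_k(\cdot,0)$ increases only at sites with $D(y)>k$, and then by at most one. So $1-\mu_\pm(0)-\sum_i(k\wedge i)(\rho_\pm)^1_i$ lies between $0$ and the probability that $D(0)>k$ under the product measure $\mu_\pm^{\otimes\Z}$. Letting $k\to\infty$ verifies the hypothesis of Corollary \ref{balls}.
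\end{proof}

\end{document}
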